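\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage{esint}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Spherical maximal estimates without smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spherical maximal theorems of Stein and Bourgain hold for the boundary of any convex body in $\R^n$, $n \geq 2$, whose Gaussian curvature $\kappa$ is bounded below almost everywhere. No smoothness is assumed. The associated $\delta$-discretised operator has norm comparable to $(\log \delta^{-1})^{1/n}$ at the critical exponent, which sharpens and extends an estimate of Hickman and Jan\v{c}ar for spheres. More generally, we find the sharp range of $L^p$ bounds under the hypothesis $\kappa^{-1} \in L^{s,\infty}$, for every $s > 0$.
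\end{abstract}

\maketitle

\section{Introduction}

\subsection{The spherical maximal theorem and its discretisation}
Fix $n \geq 2$ and a convex body $K \subset \R^n$, that is, a compact convex set with non-empty interior. Write $\sigma$ for surface measure on $\partial K$ and, for $0 < \delta < 1/2$, write $C^{\delta}(x,r)$ for the $\delta$-neighbourhood of $x + r\partial K$. We study the operators
\begin{equation*}
 M_K f(x) := \sup_{r>0} \int_{\partial K} |f(x+ry)| \,\ud\sigma(y), \qquad M_K^{\delta} f(x) := \sup_{1 \leq r \leq 2} \fint_{C^{\delta}(x,r)} |f|,
\end{equation*}
defined for $f \in C_c(\R^n)$ and $f \in L^1_{\loc}(\R^n)$ respectively.

If $K$ is the unit ball, then $M_K$ is bounded on $L^p$ precisely when $p > p_n := \frac{n}{n-1}$. This is due to Stein~\cite{Stein} for $n \geq 3$ and to Bourgain~\cite{Bourgain86} for $n = 2$. At $p = p_n$, a restricted weak type inequality holds for $n \geq 3$ \cite{Bourgain85} and fails for $n = 2$ \cite{STW}. By analysing intersections of annuli, Hickman and Jan\v{c}ar proved the following discretised form of these results.

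\begin{theorem}[\cite{HJ}]\label{thm: HJ}
If $K$ is the unit ball, $n \geq 2$ and $p \geq p_n$, then
\begin{equation*}
 \|M_K^{\delta}\|_{L^p \to L^p} \lesssim (\log \delta^{-1})^{p_n/p}.
\end{equation*}
\end{theorem}

\subsection{Maximal estimates for rough convex surfaces}
We replace the logarithmic factor in Theorem~\ref{thm: HJ} by the optimal one, and do so for surfaces which need not even be $C^1$.

By Alexandrov's theorem, the boundary of any convex body has a Gaussian curvature $\kappa$ at $\sigma$-almost every point. For $0 < s < \infty$, we say that $K$ satisfies $(\mathrm{C}_s)$ if
\begin{equation*}
 \sigma\{ y \in \partial K : \kappa(y) < t \} \lesssim t^s \qquad \textrm{for all $t > 0$.}
\end{equation*}
We say that $K$ satisfies $(\mathrm{C}_{\infty})$ if $\kappa \gtrsim 1$ almost everywhere. For instance, $(\mathrm{C}_{\infty})$ holds for $C^2$ bodies with positive curvature, and for any body which is an intersection of a family of unit balls. These conditions impose no upper bound on the curvature, and no lower bound on the individual principal curvatures.

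\begin{theorem}\label{thm: disc}
Suppose the convex body $K \subset \R^n$ satisfies $(\mathrm{C}_s)$, where either $n \geq 3$ and $s > \frac{1}{n-2}$, or $n = 2$ and $s = \infty$. Then, for all $0 < \delta < 1/2$,
\begin{equation*}
 \|M_K^{\delta}\|_{L^p \to L^p} \sim \mathfrak{B}_p(\delta) :=
 \begin{cases}
  \delta^{\,n-1-n/p} & \textrm{if $1 \leq p < p_n$,} \\
  (\log \delta^{-1})^{1/n} & \textrm{if $p = p_n$,} \\
  1 & \textrm{if $p > p_n$.}
 \end{cases}
\end{equation*}
\end{theorem}

We also treat the full operator $M_K$, under each of the conditions $(\mathrm{C}_s)$.

\begin{theorem}\label{thm: main}
Let $n \geq 2$ and $0 < s \leq \infty$, and set
\begin{equation*}
 p_{n,s} := \frac{\max\{n, \, 2 + 1/s\}}{n-1}.
\end{equation*}
\begin{enumerate}[a)]
 \item If $K$ satisfies $(\mathrm{C}_s)$, then $M_K$ is bounded on $L^p(\R^n)$ for all $p > p_{n,s}$.
 \item If in addition $n \geq 3$ and $s > \frac{1}{n-2}$, then $M_K$ is bounded from $L^{p_n,1}(\R^n)$ to $L^{p_n,\infty}(\R^n)$.
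 \item There exists a convex body satisfying $(\mathrm{C}_s)$ for which $M_K$ is unbounded on $L^p(\R^n)$ for all $p \leq p_{n,s}$.
\end{enumerate}
\end{theorem}

Thus, $(\mathrm{C}_s)$ guarantees the spherical range $p > p_n$ if and only if $s \geq \frac{1}{n-2}$, where the threshold is read as $\infty$ in the plane. The example behind part c) also shows that Theorem~\ref{thm: disc} fails below this threshold. We do not decide whether Theorem~\ref{thm: disc} and part b) hold at the single value $s = \frac{1}{n-2}$ when $n \geq 3$. Note also that $p_{n,s}$ is the critical exponent for the class $(\mathrm{C}_s)$; a particular body in the class may do better.

\subsection{Smooth vs rough surfaces}
Greenleaf~\cite{Greenleaf} extended Stein's theorem to smooth hypersurfaces with non-vanishing curvature, and Rubio de Francia~\cite{RdF} showed that Fourier decay of order $b > 1/2$ gives $L^p$ bounds for $p > 1 + \frac{1}{2b}$. Smooth convex surfaces of finite type were studied by Nagel--Seeger--Wainger~\cite{NSW}, Iosevich--Sawyer~\cite{IS} and Iosevich--Sawyer--Seeger~\cite{ISS}, building on the decay estimates of \cite{BNW}. The closest of these works to ours is \cite{NSW}, where maximal bounds are expressed through the areas of caps, and we make no claim of novelty for surfaces in that class. Likewise, for the ball itself, Theorem~\ref{thm: disc} can be extracted from known Fourier analytic results: for $n \geq 3$ one may use the endpoint estimates of Lee~\cite{Lee}.

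More recently, Oh~\cite{Oh} treated smooth surfaces with decay of order $1/2$, Lee--Oh~\cite{LO} obtained optimally damped estimates for convex analytic surfaces in low dimensions, and Lee--Zhao~\cite{LZ} completed the $L^p \to L^q$ theory for spheres. The slicing method of \cite{HJ} was applied to the strong spherical maximal function in \cite{HZ}, and the sharp range for that operator is now known \cite{Chen, LLO}.

Harmonic analysis on arbitrary convex boundaries has been developed for planar Riesz means \cite{SZ}, average Fourier decay \cite{BHI} and lacunary maximal functions \cite{SW, CW}. For the full maximal operator, the obstacle is that the Fourier decay used in the smooth theory can be false. We know of no earlier proof of the range $p > p_n$ for $n \geq 4$, even for $C^2$ bodies with positive curvature. In contrast with \cite{HJ}, our proof does use the Fourier transform. However, curvature enters the main argument only through the geometry of caps.

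\subsection{Notational conventions}
We write $d := n-1$ and $x = (x', x_n) \in \R^d \times \R$, and $\B$ denotes the closed unit ball of $\R^d$. The relation $A \lesssim B$ means $A \leq CB$, and $A \sim B$ means $A \lesssim B \lesssim A$. Constants may depend on $n$, $K$, $s$ and the exponents in play, but never on $\delta$ or on a dyadic parameter. We abbreviate $\|T\|_{L^p \to L^p}$ to $\|T\|_{p \to p}$.

\section{Summary of the proof}

\subsection{The enemy: loss of Fourier decay}
In Stein's argument, the part of the local maximal operator at frequency $2^k$ has norm $O(2^k)$ on $L^1$ and $O(2^{-k(n-2)/2})$ on $L^2$. The second bound comes from Fourier decay of order $d/2$. To see that this is unavailable here, let $d \geq 3$, take a non-negative bump function $\chi$ on $(1,2)$, and set
\begin{equation*}
 V(t) := t^{d/2} + \varepsilon \chi(t) \sum_{k \geq 1} k^{-2} 4^{-k} \cos(2^k t), \qquad \phi(y) := V^{-1}(|y|^d).
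\end{equation*}
For small $\varepsilon > 0$, the function $\phi$ is $C^2$ with positive definite Hessian. Integrating over its level sets, one finds that $|\int e^{-i2^k \phi} a| \sim k^{-2}2^{-k}$ for large $k$, where $a$ is a smooth cutoff to a large ball. So there is no decay beyond order $1$, and the theorem of \cite{RdF} gives at best $p > 3/2$, whatever the dimension.

\subsection{Defeating the enemy}
The poor decay comes from points of the surface which are far from the supporting hyperplane normal to the frequency $\xi$. We therefore decompose the pairs (point, frequency) according to the height $2^{-j}$ of the point above this hyperplane, and write $|\xi| \sim 2^{j+\ell}$. When $\ell \geq 1$ the phase is non-stationary. Convexity permits one integration by parts, which gains $2^{-\ell}$, and the key point is that this gain holds for the $L^1$ norm of the kernel as well as for the multiplier.

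Consider the caps of height $2^{-j}$ in some family, each of area at most $\alpha$ and of total area $W$. The corresponding local maximal operator has norm
\begin{equation*}
 O(2^j W) \quad \textrm{on $L^1$} \qquad \textrm{and} \qquad O(2^{(j-\ell)/2}\alpha) \quad \textrm{on $L^2$.}
\end{equation*}
For $\alpha = 2^{-jd/2}$ and $W = 1$, these are Stein's bounds with $j$ in place of $k$, together with a summable factor in $\ell$. In this way, the height takes over the role of the frequency.

Caps of a rough surface can have any shape, so the decomposition must be affine invariant. We show that unusually large caps have small total area, by the curvature hypothesis, and that unusually thin caps do too, by convexity alone. This leaves enough room for the endpoint estimates. In the plane, a further small gain is needed, which comes from an $L^4$ argument.

\section{Proof of Theorems~\ref{thm: disc} and~\ref{thm: main}}

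\subsection{Initial reductions}
Given a finite measure $\nu$ on $\R^n$, let $\nu_r$ be its push-forward under $x \mapsto rx$ and set
\begin{equation*}
 M[\nu]f := \sup_{r > 0}|f * \nu_r|, \qquad M_{\loc}[\nu]f := \sup_{1 \leq r \leq 2}|f * \nu_r|.
\end{equation*}
Fix a non-negative $\omega \in C_c^{\infty}(\R^n)$ with $\omega \geq 1$ on $B(0,2)$, and let $\omega_{\delta} := \delta^{-n}\omega(\cdot/\delta)$. Let $\tilde\sigma$ be surface measure on $-\partial K$. Since $\partial K$ is a compact Lipschitz hypersurface, $|C^{\delta}(x,r)| \sim \delta$ for $1 \leq r \leq 2$, and
\begin{equation}\label{eq: domination}
 M_K f = M[\tilde\sigma]|f|, \qquad M_K^{\delta}f \lesssim M_{\loc}[\tilde\sigma](\omega_{\delta} * |f|).
\end{equation}

We cover $-\partial K$ by finitely many pieces, each of which is, after a rotation, the graph of a convex Lipschitz function $\phi$ over a ball $B(y_0, 2t) \subset \R^d$. We may assume that the graphs over the balls $B(y_0,t/2)$ still cover. By positivity, it suffices to treat the measure $\mu$ given by
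\begin{equation*}
 \int g \,\ud\mu := \int_{\R^d} g(\gamma(y)) a(y) \,\ud y, \qquad \gamma(y) := (y, \phi(y)),
\end{equation*}
where $a \in C_c^{\infty}(B(y_0,t))$ is non-negative.

Let $Q(y) := A(|y-y_0|^2 - 2t^2)$ with $At^2 > \sup|\phi|$. Replace $\phi$ by $\max\{\phi, Q\}$ on $B(y_0,2t)$ and by $Q$ elsewhere. This yields a convex function on $\R^d$ and does not change $\mu$. Its Alexandrov Hessian agrees almost everywhere with that of the old $\phi$ or of $Q$. On the original graph, $\kappa \sim \det D^2\phi$. The inequalities $p > p_{n,s}$ and $s > \frac{1}{n-2}$ are strict, so after decreasing $s$ we may assume that $s < \infty$ and that
\begin{equation}\label{eq: data}
 \sup_{\R^d}|\phi - Q| \lesssim 1, \qquad \int_{B} (\det D^2\phi)^{-s} \lesssim_B 1 \quad \textrm{for every ball $B$.}
\end{equation}

Finally, we mollify $\phi$ with an even, non-negative bump function. The distributional Hessian of $\phi$ is a positive semi-definite matrix measure whose absolutely continuous part is the Alexandrov Hessian \cite[Chapter 6]{EG}. The function $\det^{-s}$ is convex and decreasing on positive definite matrices. By Jensen's inequality, the mollified functions therefore satisfy \eqref{eq: data} uniformly. When $d = 1$, a lower bound $\phi'' \gtrsim 1$ is also preserved. The mollified measures converge weakly to $\mu$, so by Fatou's lemma any uniform bound for their maximal operators passes to $\mu$.

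Henceforth $\phi$ is smooth with $D^2\phi > 0$, but constants may depend on $\phi$ only through the bounds just listed. In view of \eqref{eq: domination}, the upper bounds in both theorems reduce to the following.

\begin{proposition}\label{prop: model}
Let $f \in C_c^{\infty}(\R^n)$.
\begin{enumerate}[a)]
 \item If $p > p_{n,s}$, then $\|M[\mu]f\|_p \lesssim \|f\|_p$.
 \item If $n \geq 3$ and $s > \frac{1}{n-2}$, then for every unit ball $B \subset \R^n$,
 \begin{equation*}
  \|M[\mu]f\|_{L^{p_n,\infty}} + \|M_{\loc}[\mu]f\|_{L^{p_n}(B)} \lesssim \|f\|_{L^{p_n,1}}.
 \end{equation*}
 \item If the hypotheses of \emph{b)} hold, or if $n = 2$ and $\phi'' \gtrsim 1$, then
 \begin{equation*}
  \|M_{\loc}[\mu](\omega_{\delta} * f)\|_p \lesssim \mathfrak{B}_p(\delta)\|f\|_p \qquad \textrm{for $1 \leq p \leq p_n$.}
 \end{equation*}
\end{enumerate}
\end{proposition}

\subsection{Covering by sections}
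For $v \in \R^d$, let $y_v$ be the point at which $\nabla\phi = v$. For $h > 0$, define
\begin{equation*}
 G(y,v) := \phi(y) - \phi(y_v) - v\cdot(y - y_v), \qquad S(v,h) := \{y : G(y,v) \leq h\}.
\end{equation*}
The \textit{section} $S(v,h)$ is the projection of a cap of height $h$. We only use $|v| \lesssim 1$ and $h \lesssim 1$. By \eqref{eq: data}, all these sections lie in a fixed ball. Since $\phi$ is uniformly Lipschitz on bounded sets, each contains a ball of radius $\gtrsim h$. The widths of a section define a norm
\begin{equation*}
 \|w\|_{v,h} := h^{-1}\sup_{y,z \in S(v,h)} w\cdot(y-z), \qquad \textrm{with} \quad |w| \lesssim \|w\|_{v,h} \lesssim h^{-1}|w|.
\end{equation*}
By convexity, $S(v,h) \subseteq S(v,th) \subseteq y_v + t(S(v,h) - y_v)$ for $t \geq 1$. Hence
\begin{gather}
 t^{-1}\|w\|_{v,h} \leq \|w\|_{v,th} \leq \|w\|_{v,h}, \label{eq: scales} \\
 |w\cdot(y - y_v)| \leq \|w\|_{v,h}\,(G(y,v) + h) \qquad \textrm{for all $y \in \R^d$.} \label{eq: growth}
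\end{gather}
Let $B_h(v,t) := \{v' : \|v' - v\|_{v,h} \leq t\}$. The norms vary slowly, in the following sense.

\begin{lemma}\label{lem: slow}
If $v' \in B_h(v,1/4)$, then for all $y$ and all $w \neq 0$,
\begin{equation*}
 \frac12 \leq \frac{G(y,v') + h}{G(y,v) + h} \leq \frac32 \qquad \textrm{and} \qquad \frac13 \leq \frac{\|w\|_{v',h}}{\|w\|_{v,h}} \leq 3.
\end{equation*}
\end{lemma}

\begin{proof}
Let $F(y) := G(y,v) - (v'-v)\cdot(y - y_v)$, so that $G(\cdot,v') = F - \min F$. By \eqref{eq: growth}, we have $|F - G(\cdot,v)| \leq \frac14(G(\cdot,v) + h)$. As $F(y_v) = 0$, this gives $-h/4 \leq \min F \leq 0$, and the first claim follows. Consequently, $S(v',h) \subseteq S(v,3h)$ and $S(v,h) \subseteq S(v',2h)$. The second claim now follows from \eqref{eq: scales}.
\end{proof}

We use the standard partition of unity for a slowly varying metric; compare \cite[\S1.4]{Hormander}. Fix a constant $R \geq 1$ with $|\nabla\phi| \leq R$ on $\supp a$, and put $\varepsilon_0 := (100d)^{-1}$. For $j \geq 0$ and $h := 2^{-j}$, let $V_j$ be a maximal subset of $\{|v| \leq 3R\}$ such that the balls $B_h(u,\varepsilon_0)$, $u \in V_j$, are disjoint. If two balls of radius $1/4$ meet, then by Lemma~\ref{lem: slow} their norms agree up to a factor of $9$. Hence the $B_h(u,10\varepsilon_0)$ cover $\{|v| \leq 3R\}$ and, by comparing volumes, the $B_h(u,1/4)$ have bounded overlap.

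For $u \in V_j$, write $S_u := S(u,h)$, suppressing $j$. John's theorem provides a point $c_u$ and a positive definite matrix $A_u$ with
\begin{equation*}
 c_u + A_u\B \subseteq S_u \subseteq c_u + dA_u\B, \qquad \textrm{so that} \qquad 2|A_uw| \leq h\|w\|_{u,h} \leq 2d|A_uw|.
\end{equation*}
The eigenvalues of $A_u$ are $\gtrsim h$ and $\lesssim 1$. Take a fixed bump function equal to $1$ on $5\varepsilon_0\B$ and supported in $10\varepsilon_0\B$, evaluate it at $h^{-1}A_u(v-u)$, and divide by the sum over $u$. We obtain a partition of unity $(\beta_{j,u})_{u \in V_j}$ on $\{|v| \leq 3R\}$, where $\beta_{j,u}$ is supported in $B_h(u,1/4)$ and has bounded derivatives of each order in the variable $h^{-1}A_u(v-u)$.

The sections $S_u$ may overlap heavily, but their central parts do not. This is a form of the economic cap covering principle of B\'ar\'any--Larman~\cite{BL}.

\begin{lemma}\label{lem: packing}
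For each $j$, the ellipsoids $E_u := c_u + \frac12A_u\B$, $u \in V_j$, have bounded overlap.
\end{lemma}

\begin{proof}
Suppose $y \in E_u \cap E_{u'}$ and $z \in \frac12A_u\B$, so that $y + z \in S_u$. In the identity
\begin{equation*}
 G(y+z,u') - G(y,u') = G(y+z,u) - G(y,u) - (u'-u)\cdot z,
\end{equation*}
the left-hand side is at least $-h$, whilst $G(y+z,u) - G(y,u) \leq h$. Applying this to $\pm z$ gives $|(u'-u)\cdot z| \leq 2h$, and so $\|u'-u\|_{u,h} \lesssim 1$. The same identity now shows that $y + \frac12A_u\B \subseteq S(u',4h)$, whence $\|\cdot\|_{u,h} \lesssim \|\cdot\|_{u',h}$. By symmetry, the two norms are comparable. Thus, for fixed $y$ and $u$, the disjoint balls $B_h(u',\varepsilon_0)$ lie in some $B_h(u,C)$ and have volume comparable to it. There can only be $O(1)$ of them.
\end{proof}

\subsection{Bounding the areas of the section families}
Let $V_{j,i,m}$ be the set of $u \in V_j$ for which $i$ and $m$ are the least non-negative integers satisfying
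\begin{equation*}
 |S_u| \leq 2^i h^{d/2} \qquad \textrm{and} \qquad A_u \geq 2^{-m}h^{1/2} I.
\end{equation*}
Here $i$ measures how large the section is, and $m$ measures how thin it is.

\begin{lemma}\label{lem: area}
We have
\begin{equation*}
 \sum_{u \in V_{j,i,m}} |S_u| \lesssim W_{i,m} := \min\{2^{-2si}, 2^{-2m}\}.
\end{equation*}
Furthermore, $V_{j,i,m}$ is empty unless $i \leq \frac{dj}{2+4s} + O(1)$ and $m \leq \frac j2 + O(1)$.
\end{lemma}

The bound in $m$ is a relative of the rolling ball lemma of Sch\"utt--Werner~\cite{SchW}.

\begin{proof}[Proof (of Lemma~\ref{lem: area})]
By Lemma~\ref{lem: packing}, the sum is $\lesssim |\bigcup_u E_u| \lesssim 1$, with the union over $u \in V_{j,i,m}$. So we may assume $i \geq 1$ when proving the first bound and $m \geq 1$ when proving the second. The convex function
\begin{equation}\label{eq: psi}
 \psi_u(z) := h^{-1}G(c_u + A_uz, u)
\end{equation}
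takes values in $[0,1]$ on $\B$. Testing $\Delta\psi_u \geq 0$ against a bump function gives $\int_{\B/2}\Delta\psi_u \lesssim 1$, and so $\det D^2\psi_u \lesssim 1$ on at least half of $\B/2$. This means that $\det D^2\phi \lesssim h^d|S_u|^{-2} \lesssim 2^{-2i}$ on at least half of $E_u$. Therefore
\begin{equation*}
 2^{2si}|S_u| \lesssim \int_{E_u}(\det D^2\phi)^{-s},
\end{equation*}
and the first bound follows from Lemma~\ref{lem: packing} and \eqref{eq: data}.

Now let $t := 2^{1-m}h^{1/2}$. Each $S_u$ has width at most $2dt$ in some unit direction $e$. If $y \in S_u$ and $|z\cdot e| \geq 10dt$, then $G(y+z,u) \geq 3h$ by \eqref{eq: growth}. Let $\pi$ be the uniform probability measure on $Ct\B$, where $C = C_d$ is so large that $\pi\{|z\cdot e| \geq 10dt\} \geq 2/3$. Since $\pi$ has mean zero and $G \geq 0$,
\begin{equation*}
 \phi * \pi(y) - \phi(y) = \int G(y+z,u)\,\ud\pi(z) - G(y,u) \geq h \qquad \textrm{for $y \in S_u$.}
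\end{equation*}
By convexity, $\phi*\pi - \phi \geq 0$ everywhere. If $\chi \geq 0$ is a fixed smooth cutoff equal to $1$ on all the sections, then
\begin{equation*}
 h\Big|\bigcup_u E_u\Big| \leq \int \chi\,(\phi*\pi - \phi) = \int \phi\,(\chi*\pi - \chi) \lesssim t^2.
\end{equation*}
This gives the second bound. Finally, if $u \in V_{j,i,m}$ with $i \geq 1$, then $2^{i-1}h^{d/2} \leq |S_u| \lesssim 2^{-2si}$, which restricts $i$. The restriction on $m$ holds because $A_u \gtrsim hI$.
\end{proof}

\subsection{Decomposing the measure}
Let $1 = \sum_{k \geq 0}\varphi_k$ be a Littlewood--Paley decomposition of $\R^n$, where $\varphi_k = \varphi(2^{-k}\,\cdot\,)$ is supported in $2^{k-1} \leq |\xi| \leq 2^{k+1}$ for $k \geq 1$. Define $\mu^k$ by $\widehat{\mu^k} := \varphi_k\widehat\mu$. For a function $b$ on $\R^d$, let $b\mu$ be the measure defined like $\mu$ but with density $ab$. Put $v(\xi) := -\xi'/\xi_n$, and fix $\beta_{\circ} \in C_c^{\infty}(\{|v| < 3R\})$ equal to $1$ for $|v| \leq 2R$.

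For $u \in V_j$, let $\chi_{j,u}(y) := \chi(2^jG(y,u))$. Here $\chi \in C_c^{\infty}(\R)$ equals $1$ on $[0,C_0]$, and $C_0 \geq 5$ is so large that $\chi_{0,u} = 1$ on $\supp a$ for all $u \in V_0$. Given $j, \ell \geq 0$ with $k := j + \ell \geq 1$, and $u \in V_j$, $u' \in V_{j+1}$, set
\begin{equation*}
 \beta_{u,u'} := \beta_{\circ}\,\beta_{j,u}\,\beta_{j+1,u'}, \qquad b_{u,u'} := \begin{cases} \chi_{j,u} - \chi_{j+1,u'} & \textrm{if $\ell \geq 1$,} \\ \chi_{j,u} & \textrm{if $\ell = 0$.} \end{cases}
\end{equation*}
Define functions $\mu_{j,\ell,u}$ and $\rho_k$ by
\begin{align}
 \widehat{\mu_{j,\ell,u}}(\xi) &:= \varphi_k(\xi)\sum_{u' \in V_{j+1}} \beta_{u,u'}(v(\xi))\,\widehat{b_{u,u'}\mu}(\xi), \label{eq: piece} \\
 \widehat{\rho_k}(\xi) &:= \varphi_k(\xi)\big(1 - \beta_{\circ}(v(\xi))\big)\widehat\mu(\xi), \nonumber
\end{align}
and put $\mu_{0,0,u} := 0$. Let $X_j(y,v) := \sum_{u \in V_j}\beta_{j,u}(v)\chi_{j,u}(y)$. For $y \in \supp a$ and $|v| \leq 3R$ we have $1 = X_0 = \sum_{j<k}(X_j - X_{j+1}) + X_k$, and therefore
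\begin{equation}\label{eq: decomposition}
 \mu^k = \rho_k + \sum_{j+\ell = k}\,\sum_{u \in V_j}\mu_{j,\ell,u} \qquad \textrm{for $k \geq 1$.}
\end{equation}

\begin{lemma}\label{lem: piece}
For every $N \geq 0$,
\begin{gather}
 \int (1+|x|)^N\big(|\mu_{j,\ell,u}(x)| + 2^{-j-\ell}|\nabla\mu_{j,\ell,u}(x)|\big)\,\ud x \lesssim_N 2^{-\ell}|S_u|, \label{eq: L1} \\
 |\mu_{j,\ell,u}(x)| \lesssim_N 2^{j+n\ell}(1+|x|)^{-N}\big(1 + |A_u^{-1}(x'-c_u)|\big)^{-N}. \label{eq: Linfty}
\end{gather}
The function $\rho_k$ satisfies \eqref{eq: L1} with $j = 0$, $\ell = k$ and $|S_u|$ replaced by $1$.
\end{lemma}

This is a rescaled version of the next lemma, which makes no demand on the size of $D^2\psi$.

\begin{lemma}\label{lem: parts}
Let $\psi \in C^{\infty}(\R^d)$ be convex and $L \geq 1$. Let $\eta \in C_c^{\infty}(\R^n)$ be supported in $|\zeta| \lesssim 1$, with derivatives of each order $O(1)$. Let $b \in C_c^{\infty}(\R^d)$ be such that
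\begin{equation*}
 |z| + |\psi(z)| + |b(z)| \lesssim 1 \quad \textrm{and} \quad |\nabla b(z)| \lesssim 1 + |\nabla\psi(z)| \qquad \textrm{for $z \in \supp b$.}
\end{equation*}
If $L > 1$, assume also that
\begin{equation}\label{eq: nonstationary}
 |\zeta' + \zeta_n\nabla\psi(z)| \gtrsim 1 + |\nabla\psi(z)| \qquad \textrm{for $z \in \supp b$, $\zeta \in \supp\eta$.}
\end{equation}
Define $H$ by $\widehat H(L\zeta) := \eta(\zeta)\int e^{-iL(\zeta'\cdot z + \zeta_n\psi(z))}b(z)\,\ud z$. Then, for every $N \geq 0$,
\begin{equation*}
 \int (1+|x|)^N\big(L|H(x)| + |\nabla H(x)|\big)\,\ud x \lesssim_N 1, \qquad |H(x)| \lesssim_N L^n(1+|x|)^{-N}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $g := 1 + (1+|\nabla\psi|)^{-2}\Delta\psi$. Along any line in the $l$-th coordinate direction, $\partial_l\psi$ is increasing, and so $\int (1+|\partial_l\psi|)^{-2}\partial_l^2\psi\,\ud z_l \leq 2$. Hence $\int_{\supp b}g \lesssim 1$. We claim that
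\begin{equation*}
 \widehat H(L\zeta) = L^{-1}\int_{\supp b} e^{-iL(\zeta'\cdot z + \zeta_n\psi(z))}\eta_z(\zeta)\,\ud z,
\end{equation*}
where $\eta_z$ is supported in $\supp\eta$ and has derivatives of each order $O(g(z))$.

This is clear if $L = 1$. Otherwise, let $Y := \zeta' + \zeta_n\nabla\psi(z)$ and integrate by parts once. The identity holds with
\begin{equation*}
 \eta_z = -i\eta\,\mathrm{div}_z\Big(\frac{bY}{|Y|^2}\Big) = -i\eta\Big(\frac{\nabla b\cdot Y}{|Y|^2} + b\,\zeta_n\frac{\Delta\psi}{|Y|^2} - 2b\,\zeta_n\frac{\langle D^2\psi\, Y, Y\rangle}{|Y|^4}\Big).
\end{equation*}
By convexity, $\|D^2\psi\| \leq \Delta\psi$. Moreover, $Y$ is linear in $\zeta$, and $|\partial_{\zeta}Y| \lesssim |Y|$ by \eqref{eq: nonstationary}. This proves the claim. Inverting the Fourier transform, we obtain
\begin{equation*}
 L|H(x)| + |\nabla H(x)| \lesssim_N \int_{\supp b} L^n\big(1 + L|x - (z,\psi(z))|\big)^{-N}g(z)\,\ud z
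\end{equation*}
for every $N$, which implies both estimates.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem: piece})]
For $\rho_k$, apply Lemma~\ref{lem: parts} with $\psi = \phi$, $b = a$ and $L = 2^k$. Condition \eqref{eq: nonstationary} holds because $|\zeta'| \geq 2R|\zeta_n|$ on the support of the symbol.

Now consider a term of \eqref{eq: piece}, and let $v \in \supp\beta_{u,u'}$. By Lemma~\ref{lem: slow} and \eqref{eq: scales}, the norms $\|\cdot\|_{u,h}$ and $\|\cdot\|_{u',h/2}$ are both comparable to $\|\cdot\|_{v,h}$. In particular, $\|u-u'\|_{u,h} \lesssim 1$, and only $O(1)$ values of $u'$ contribute. Lemma~\ref{lem: slow} also shows that $y_v \in S_u$ and $\supp b_{u,u'} \subseteq S(u,Ch)$, and that $\chi_{j,u}(y) = \chi_{j+1,u'}(y) = 1$ whenever $G(y,v) \leq h$. So if $\ell \geq 1$ and $y \in \supp b_{u,u'}$, convexity gives
\begin{equation*}
 h \leq G(y,v) \leq (\nabla\phi(y) - v)\cdot(y - y_v) \lesssim h\|\nabla\phi(y) - v\|_{u,h}.
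\end{equation*}
Since $\|v - u\|_{u,h} \leq 1/4$, it follows that
\begin{equation}\label{eq: separation}
 \|\nabla\phi(y) - v\|_{u,h} \gtrsim 1 + \|\nabla\phi(y) - u\|_{u,h}.
\end{equation}

The graph of the function $\psi_u$ from \eqref{eq: psi} is sent to the graph of $\phi$ by the affine map
\begin{equation*}
 T(z,z_n) := \big(y, \ \phi(y_u) + u\cdot(y - y_u) + hz_n\big), \qquad y := c_u + A_uz.
\end{equation*}
Put $L := 2^{\ell}$ and use the dual variable $\zeta := L^{-1}(A_u(\xi' + \xi_nu), h\xi_n)$. Then
\begin{equation*}
 \zeta_n = 2^{-k}\xi_n, \qquad v(\xi) = u - hA_u^{-1}\zeta'/\zeta_n, \qquad \nabla\psi_u(z) = h^{-1}A_u(\nabla\phi(y) - u).
\end{equation*}
Let $\eta(\zeta) := \varphi_k(\xi)\beta_{u,u'}(v(\xi))$. On its support, $|\zeta_n| \sim 1$ and $|\zeta'| \lesssim 1$. Its derivatives are bounded, by the construction of the partitions of unity and because $\|hA_u^{-1}\| \lesssim 1$.

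Let $b(z) := a(y)b_{u,u'}(y)$. On its support, $|z| + |\psi_u(z)| \lesssim 1$. The $z$-gradient of $h^{-1}G(y,u')$ is $\nabla\psi_u + h^{-1}A_u(u-u') = \nabla\psi_u + O(1)$, and so $|\nabla b| \lesssim 1 + |\nabla\psi_u|$. Finally,
\begin{equation*}
 \zeta' + \zeta_n\nabla\psi_u(z) = \zeta_nh^{-1}A_u(\nabla\phi(y) - v(\xi)),
\end{equation*}
so \eqref{eq: nonstationary} follows from \eqref{eq: separation}.

Lemma~\ref{lem: parts} therefore applies, and the term under consideration is the Fourier transform of $h^{-1}H \circ T^{-1}$. The Jacobian of $T$ is $h\det A_u \sim h|S_u|$, the linear part of $T^{-1}$ has norm $O(2^j)$, and $|x| + |A_u^{-1}(x'-c_u)| \lesssim 1 + |T^{-1}x|$. These facts give \eqref{eq: L1} and \eqref{eq: Linfty}.
\end{proof}

\subsection{The main estimate}
We group the pieces according to the families of Lemma~\ref{lem: area}, writing
\begin{equation*}
 \mu_{j,\ell,i,m} := \sum_{u \in V_{j,i,m}}\mu_{j,\ell,u}, \qquad \Lambda := 2^{\ell+i+m}.
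\end{equation*}

\begin{proposition}\label{prop: key}
There is a dimensional constant $C$ such that $\nu := \mu_{j,\ell,i,m}$ has the following properties.
\begin{enumerate}[i)]
 \item $\|M[\nu]\|_{2 \to 2} \lesssim 2^{(j-\ell)/2}\,2^{i - jd/2}$ and $\|M[\nu]\|_{\infty \to \infty} \lesssim W_{i,m}$.
 \item $|\nu(x)| \lesssim_N 2^j\Lambda^C(1+|x|)^{-N}$ for every $N \geq 0$.
 \item $|\nu(x)| \leq \Omega(x/|x|)\,|x|^{-d}(1+|x|)^{-2}$, where $\Omega$ is a function on $S^{n-1}$ with
 \begin{equation*}
  \|\Omega\|_1 \lesssim 2^jW_{i,m} \qquad \textrm{and} \qquad \|\Omega\|_{\infty} \lesssim 2^j\Lambda^C.
 \end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
i) The $L^{\infty}$ bound follows from \eqref{eq: L1} and Lemma~\ref{lem: area}. The Fourier supports of the $\mu_{j,\ell,u}$ have bounded overlap as $u$ varies, so \eqref{eq: L1} also gives $|\widehat\nu| + |\nabla\widehat\nu| \lesssim 2^{-\ell}2^{i-jd/2}$. We have
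\begin{equation*}
 \sup_{r>0}|f*\nu_r|^2 \leq 2\int_0^{\infty}|f*\nu_r|\,|r\partial_r(f*\nu_r)|\,\frac{\ud r}{r}.
\end{equation*}
As $\widehat\nu$ is supported in $|\xi| \sim 2^k$ with $k = j + \ell$, Cauchy--Schwarz and Plancherel's theorem yield
\begin{equation}\label{eq: Sobolev}
 \|M[\nu]\|_{2 \to 2} \lesssim 2^{k/2}\big(\|\widehat\nu\|_{\infty} + \|\nabla\widehat\nu\|_{\infty}\big),
\end{equation}
which is the desired bound.

ii) For $u \in V_{j,i,m}$, the eigenvalues of $A_u$ are at least $\Lambda^{-1}h^{1/2}$. By the bound on their product, they are also $O(\Lambda^dh^{1/2})$. If $t \geq 1$ and $|A_u^{-1}(x'-c_u)| \leq t$, then $E_u$ lies within $O(t\Lambda^dh^{1/2})$ of $x'$. By Lemma~\ref{lem: packing}, this happens for only $O(t^d\Lambda^{d(d+1)})$ values of $u$. Now sum \eqref{eq: Linfty}.

iii) Let $\Omega(e) := \sup_{t > 0}t^d(1+t)^2|\nu(te)|$. The $L^{\infty}$ bound follows from ii). Writing $\nu(te)$ as an integral of its radial derivative over $(t,\infty)$, we see that
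\begin{equation*}
 \Omega(e) \leq \int_0^{\infty}r^d(1+r)^2|\nabla\nu(re)|\,\ud r.
\end{equation*}
Hence $\|\Omega\|_1 \leq \int(1+|x|)^2|\nabla\nu(x)|\,\ud x \lesssim 2^jW_{i,m}$, by \eqref{eq: L1} and Lemma~\ref{lem: area}.
\end{proof}

Part iii) implies that $M[\nu]f \lesssim \mathcal{M}_{\Omega}f$, where
\begin{equation*}
 \mathcal{M}_{\Omega}f(x) := \sup_{r>0}r^{-n}\int_{|y|<r}\Omega(y/|y|)\,|f(x-y)|\,\ud y.
\end{equation*}
We use two known bounds for this operator: for $\Omega \geq 0$ and $q > 1$,
\begin{equation}\label{eq: rough}
 \|\mathcal{M}_{\Omega}f\|_q \lesssim_q \|\Omega\|_1\|f\|_q, \qquad \|\mathcal{M}_{\Omega}f\|_{L^{1,\infty}} \lesssim_q \|\Omega\|_q\|f\|_1.
\end{equation}
The first follows from polar coordinates and the one-dimensional Hardy--Littlewood theorem. The second follows from the theorem of Christ and Rubio de Francia~\cite{CR} that $\mathcal{M}_{\Omega}$ is of weak type $(1,1)$ whenever $\Omega \in L\log^+L(S^{n-1})$. (The dependence on $\|\Omega\|_q$ is automatic: otherwise, an $L^q$-convergent sum of non-negative functions would contradict that theorem.)

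\subsection{A gain in the plane}
When $n = 2$, Proposition~\ref{prop: key} gives no decay in $j$. The next estimate supplies some. Its proof follows the $L^4$ strategy of Mockenhaupt--Seeger--Sogge~\cite{MSS}, combined with a single high/low splitting of the kind used in \cite{GMW}.

\begin{proposition}\label{prop: plane}
If $n = 2$, then $\|M[\mu_{j,\ell,i,m}]\|_{4 \to 4} \lesssim \Lambda^C2^{-j/80}$.
\end{proposition}

\begin{proof}
Write $\nu := \mu_{j,\ell,i,m}$, $k := j + \ell$, $\lambda := 2^{j/2}$ and $P := \lambda^{1/5}$. The notation $A \lessapprox B$ will mean $A \lesssim \Lambda^CB$ for some constant $C$. Let $\tilde\varphi_k$ be a smooth cutoff to $|\xi| \sim 2^k$, equal to $1$ on $2^{k-2} \leq |\xi| \leq 2^{k+1}$, and let $\Delta_k$ be the corresponding multiplier operator.

\medskip\noindent\textit{Step 1: Reductions.}
For $2^l \leq r \leq 2^{l+1}$ we have $f * \nu_r = \Delta_{k-l}f * \nu_r$. Since $\sum_{l \in \mathbb{Z}}\|\Delta_lf\|_4^4 \lesssim \|f\|_4^4$, by scaling it suffices to bound $M_{\loc}[\nu]$. By Proposition~\ref{prop: key} ii), the integral of $\sup_{1 \leq r \leq 2}|\nu_r|$ over $|x| \geq P$ is $\lessapprox \lambda^{-2}$. So we may assume that $f$ is supported in a square of side $3P$, and hence $\|f\|_2^4 \lesssim P^2\|f\|_4^4$. We treat the frequencies with $\xi_2 > 0$; the others are handled in the same way.

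For $u \in V_{j,i,m}$, the intervals $I_u := B_h(u,1/4)$ and $S_u$ have lengths $\gtrapprox \lambda^{-1}$ and $\lessapprox \lambda^{-1}$. The $I_u$ have bounded overlap, as do the middle halves $E_u$ of the $S_u$. Let $D \geq 1$ be a large constant. We can sort the pairs $(u,u')$ contributing to $\nu$ into $\lessapprox 1$ families, within each of which both the $I_u$ and the $S_u$ are $D/\lambda$-separated. Fix one family and label its members by $\theta = 1, \dots, \Theta$ in increasing order of $u = u_{\theta}$, so that $\Theta \lesssim \lambda$. The function $v \mapsto y_v$ is increasing and maps $I_{\theta}$ into $S_{\theta}$, so the $S_{\theta}$ occur in the same order as the $I_{\theta}$.

Define $g_{\theta}$ by $\widehat{g_{\theta}}(\xi) := 1_{\{\xi_2 > 0\}}\tilde\varphi_k(\xi)\beta_{\theta}(v(\xi))\widehat f(\xi)$. These multipliers have boundedly overlapping supports. By the change of variables in the proof of Lemma~\ref{lem: piece}, their kernels are bounded in $L^1$. Interpolating between $L^2$ and $L^{\infty}$, we get $\sum_{\theta}\|g_{\theta}\|_q^q \lesssim \|f\|_q^q$ for $q = 2, 4$. Choose a Schwartz function $w$ with $|w| \geq 1$ on $[1,2]$ and $\supp\widehat w \subseteq [-1,1]$, and set
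\begin{equation*}
 F_{\theta}(x,r) := w(r)\int g_{\theta}(x - r\gamma(y))\,b_{\theta}(y)a(y)\,\ud y, \qquad F := \sum_{\theta}F_{\theta}.
\end{equation*}
By Minkowski's inequality,
\begin{equation}\label{eq: trivial}
 \sum_{\theta}\|F_{\theta}(\cdot,r)\|_q^q \lessapprox \lambda^{-q}|w(r)|^q\|f\|_q^q \qquad \textrm{for $q = 2, 4$.}
\end{equation}
The factor $\varphi_k(r\xi)$ has been omitted from $F$; it is controlled by the Hardy--Littlewood maximal operator. The Fourier transform of $F$ in $r$ is supported in $|\tau| \lesssim 2^k \lessapprox \lambda^2$. By Bernstein's inequality, it is therefore enough to prove
\begin{equation}\label{eq: plane goal}
 \|F\|_{L^4(\R^3)}^4 \lessapprox \lambda^{-2-1/10}\|f\|_4^4.
\end{equation}

\medskip\noindent\textit{Step 2: Counting chords.}
Let $\phi^*(v) := vy_v - \phi(y_v)$, a convex function with derivative $y_v$. With $v = v(\xi)$, we have $-\xi\cdot\gamma(y) = \xi_2(\phi^*(v) - G(y,v))$. Also, $G(y,v) \lesssim h$ for $v \in I_{\theta}$ and $y \in S(u_{\theta},Ch)$. Writing $y_{\theta} := y_{u_{\theta}}$, we conclude that $\widehat{F_{\theta}}$ is supported in a set $\Pi_{\theta}$ of points $(\xi,\tau)$ satisfying
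\begin{equation*}
 \xi_2 \sim 2^k, \qquad v(\xi) \in I_{\theta}, \qquad |\tau - \xi_2\phi^*(v(\xi))| \lesssim 2^{\ell}, \qquad |\tau + \xi\cdot\gamma(y_{\theta})| \lesssim 2^{\ell}.
\end{equation*}

Suppose $(\xi,\tau) \in \Pi_{\theta_1} + \Pi_{\theta_2}$ with $\theta_1 \leq \theta_2$. Then there are $v_1 \leq v_2$, with $v_1 \in I_{\theta_1}$ and $v_2 \in I_{\theta_2}$, such that $v(\xi) \in [v_1,v_2]$ and the chord of the graph of $\phi^*$ over $[v_1,v_2]$ has height $\tau/\xi_2 + O(\lambda^{-2})$ at $v(\xi)$. Let $\phi_0$ be the affine function defining this chord (or the tangent line, if $v_1 = v_2$). If $v_2' \in I_{\theta_2'}$ with $\theta_2' \geq \theta_2 + 2$, then our separation conditions give
\begin{equation*}
 \phi^*(v_2') - \phi_0(v_2') \geq \int_{v_2}^{v_2'}(y_v - y_{v_2})\,\ud v \geq (D/\lambda)^2.
\end{equation*}
The same bound holds at any $v_1' \in I_{\theta_1'}$ with $\theta_1' \leq \theta_1 - 2$. The chord over $[v_1',v_2']$ thus lies at least $(D/\lambda)^2$ above $\phi_0$. If $D$ is large, this rules out $(\xi,\tau) \in \Pi_{\theta_1'} + \Pi_{\theta_2'}$.

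Hence, for each value of $\theta_1 + \theta_2$, a given point lies in $O(1)$ of the sets $\Pi_{\theta_1} + \Pi_{\theta_2}$. So it lies in $O(\lambda)$ of them in total, and Plancherel's theorem gives
\begin{equation}\label{eq: square function}
 \|F\|_4^4 \lesssim \lambda\sum_{\theta_1,\theta_2}\|F_{\theta_1}F_{\theta_2}\|_2^2 = \lambda\|Z\|_2^2, \qquad Z := \sum_{\theta}|F_{\theta}|^2.
\end{equation}

\medskip\noindent\textit{Step 3: High and low frequencies.}
The Fourier support of $|F_{\theta}|^2$ lies in $\{|\tau + \xi\cdot\gamma(y_{\theta})| \lesssim 2^{\ell}\}$. We claim that a point with $|\xi| \geq P$ belongs to $\lessapprox \lambda P^{-1/2}$ of these sets. This is trivial if $P$ is bounded, so assume $P$ is large.

The function $\Phi(y) := \tau + \xi\cdot\gamma(y)$ has a monotone derivative, and $\Phi'(y_{\theta}) = \xi_1 + \xi_2u_{\theta}$. If $|\Phi'(y_{\theta})| \leq P^{1/2}$, then $|\xi_2| \gtrsim P$, and $u_{\theta}$ lies in a fixed interval of length $O(P^{-1/2})$. On the other hand, the set where $|\Phi'| > P^{1/2}$ and $|\Phi| \lesssim 2^{\ell}$ is covered by two intervals of length $O(2^{\ell}P^{-1/2})$. Both the $u_{\theta}$ and the $y_{\theta}$ are $\lambda^{-1}$-separated, so the claim follows.

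We apply Plancherel's theorem to $Z$, using the claim where $|\xi| \geq P$ and the $L^1 \to L^{\infty}$ bound for the Fourier transform in $x$ where $|\xi| < P$. Together with \eqref{eq: trivial}, this gives
\begin{align*}
 \|Z\|_2^2 &\lessapprox \lambda P^{-1/2}\sum_{\theta}\|F_{\theta}\|_4^4 + P^2\int\|Z(\cdot,r)\|_1^2\,\ud r \\
 &\lessapprox \lambda^{-4}\big(\lambda P^{-1/2}\|f\|_4^4 + P^2\|f\|_2^4\big) \lesssim \lambda^{-3-1/10}\|f\|_4^4.
\end{align*}
Inserting this into \eqref{eq: square function} proves \eqref{eq: plane goal}.
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{prop: model}}
It remains to sum the pieces. Maximal operators are interpolated after linearisation, and $c$ denotes a small positive constant.

\begin{proof}[Proof (of Proposition~\ref{prop: model})]
By \eqref{eq: decomposition},
\begin{equation*}
 M[\mu]f \leq M[\mu^0]f + \sum_{k \geq 1}M[\rho_k]f + \sum_{j,\ell,i,m}M[\mu_{j,\ell,i,m}]f,
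\end{equation*}
and likewise for $M_{\loc}$. The first term is controlled by the Hardy--Littlewood maximal function. The proof of Proposition~\ref{prop: key}, together with \eqref{eq: rough}, shows that $\|M[\rho_k]\|_{2 \to 2} \lesssim 2^{-k/2}$ and $\|M[\rho_k]\|_{q \to q} \lesssim 1$ for all $q > 1$. So the second term is also bounded on $L^p$ for $1 < p < \infty$, and only the third requires attention.

\medskip\noindent a) We may assume $p < \infty$. Let $\nu := \mu_{j,\ell,i,m}$ and $\vartheta := 2/\max\{p,p'\}$. If $p \geq 2$, interpolate the two bounds in Proposition~\ref{prop: key} i). If $p < 2$, interpolate the $L^2$ bound with the estimate $\|M[\nu]\|_{q \to q} \lesssim 2^jW_{i,m}$ from \eqref{eq: rough}, taking $q$ close to $1$. Since $i, m \lesssim 1 + j$, for every $\varepsilon > 0$ we obtain
\begin{equation}\label{eq: interpolated}
 \|M[\nu]\|_{p \to p} \lesssim_{\varepsilon} 2^{\varepsilon j}2^{-c\ell}\,2^{j/p}\big(2^{i-jd/2}\big)^{\vartheta}W_{i,m}^{1-\vartheta},
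\end{equation}
and we may take $\varepsilon = 0$ when $p \geq 2$.

Suppose $n \geq 3$, and bound $W_{i,m}$ by $2^{-2si}$. The resulting exponent
\begin{equation*}
 j/p + \vartheta(i - jd/2) - 2si(1-\vartheta)
\end{equation*}
is affine in $i$. At $i = 0$ and $i = \frac{dj}{2+4s}$ it equals
\begin{equation*}
 j\Big(\frac1p - \frac{\vartheta d}{2}\Big) \qquad \textrm{and} \qquad j\Big(\frac1p - \frac{d}{2 + 1/s}\Big)
\end{equation*}
respectively. Both brackets are negative for $p > p_{n,s}$. By Lemma~\ref{lem: area}, the norms are $O(2^{-c(j+\ell)})$ and there are $O((1+j)^2)$ pairs $(i,m)$ for each $j$. Hence the sum converges.

If $n = 2$, then $p > p_{2,s}$ means $s(p-2) > 1$. Note that
\begin{equation}\label{eq: W}
 W_{i,m} \leq 2^{-2s(1-\varepsilon)i - 2\varepsilon m} \qquad \textrm{for $0 \leq \varepsilon \leq 1$.}
\end{equation}
Thus \eqref{eq: interpolated} gives $\|M[\nu]\|_{p \to p} \lesssim 2^{-c\ell}2^{2i/p}W_{i,m}^{1-2/p} \lesssim \Lambda^{-c}$. Interpolating Proposition~\ref{prop: plane} with Proposition~\ref{prop: key} i) also gives $\|M[\nu]\|_{p \to p} \lesssim \Lambda^C2^{-cj}$. A suitably weighted geometric mean of these two bounds is summable in all four parameters.

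\medskip\noindent b) For $1 < q < p_n$, put $\alpha_1 := W_{i,m}^{1/q}\Lambda^{C/q'}$ and $\alpha_2 := 2^{i-\ell/2}$. By Proposition~\ref{prop: key}, the function $\Omega_j$ associated to $\mu_{j,\ell,i,m}$ satisfies $\|\Omega_j\|_q \lesssim 2^j\alpha_1$, and
\begin{equation*}
 \|M[\mu_{j,\ell,i,m}]\|_{2 \to 2} \lesssim 2^{-j(n-2)/2}\alpha_2.
\end{equation*}
Since $s(n-2) > 1$, by \eqref{eq: W} we may fix $q$ so close to $1$ that
\begin{equation*}
 \alpha := \alpha_1^{1-2/n}\alpha_2^{2/n} \lesssim \Lambda^{-c}.
\end{equation*}

Fix $\ell$, $i$ and $m$. We sum in $j$ by Bourgain's interpolation argument~\cite{Bourgain85}. Let $U := \sum_jM[\mu_{j,\ell,i,m}]$, define $U_{\loc}$ similarly, and suppose $|f| \leq 1_E$. For any $J \in \mathbb{Z}$, the terms with $j \leq J$ are together dominated by $\mathcal{M}_{\Omega}f$, where $\Omega := \sum_{j \leq J}\Omega_j$. Using \eqref{eq: rough} for these and the $L^2$ bound for the rest,
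\begin{equation*}
 |\{Uf > t\}| \lesssim 2^J\alpha_1t^{-1}|E| + 2^{-J(n-2)}\alpha_2^2t^{-2}|E|.
\end{equation*}
Optimising in $J$ yields $\|Uf\|_{L^{p_n,\infty}} \lesssim \alpha|E|^{1/p_n}$.

For the local operator, Proposition~\ref{prop: key} iii) and Minkowski's inequality give $\|M_{\loc}[\mu_{j,\ell,i,m}]f\|_q \lesssim 2^j\alpha_1\|f\|_1$, because $qd < n$. So for any set $E'$ of finite measure,
\begin{equation*}
 \int_{E'}U_{\loc}f \lesssim 2^J\alpha_1|E||E'|^{1/q'} + 2^{-J(n-2)/2}\alpha_2|E|^{1/2}|E'|^{1/2}.
\end{equation*}
Optimising in $J$ bounds this by $\alpha|E|^{1/p_n}|E'|^{1-1/\bar p}$, where $1/\bar p := 1/p_n - (1-2/n)/q'$. Thus $\|U_{\loc}f\|_{L^{\bar p,\infty}} \lesssim \alpha|E|^{1/p_n}$. As $\bar p > p_n$, the same bound holds in $L^{p_n}(B)$.

Both $L^{p_n,\infty}$ and $L^{p_n}(B)$ are normable. We may therefore sum over $\ell$, $i$, $m$, and over the dyadic level sets of a general $f$, to obtain b).

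\medskip\noindent c) Suppose first that $n \geq 3$. The operator enlarges supports by $O(1)$, so we may assume that $f$ is supported in a unit ball, with $\|f\|_p = 1$. Then $g := \omega_{\delta} * f$ satisfies $\|g\|_p \lesssim 1$ and $\|g\|_{\infty} \lesssim \delta^{-n/p}$. Let $g^*$ be its decreasing rearrangement. By b) and H\"older's inequality,
\begin{equation*}
 \|M_{\loc}[\mu]g\|_p \lesssim \int_0^Ct^{-1/n}g^*(t)\,\ud t \lesssim \delta^{d-n/p} + \big\|t^{-1/n}\big\|_{L^{p'}(\delta^n,C)} \lesssim \mathfrak{B}_p(\delta).
\end{equation*}

Now let $n = 2$ and $\phi'' \gtrsim 1$. Van der Corput's lemma gives $|\widehat\mu(\xi)| + |\nabla\widehat\mu(\xi)| \lesssim |\xi|^{-1/2}$, so $\|M_{\loc}[\mu^k]\|_{2 \to 2} \lesssim 1$ as in \eqref{eq: Sobolev}. Since $|\mu^k(x)| \lesssim 2^k(1+|x|)^{-3}$, we also have $\|M_{\loc}[\mu^k]\|_{1 \to 1} \lesssim 2^k$. Interpolating, and using the rapid decay of $\widehat\omega$,
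\begin{equation*}
 \|M_{\loc}[\mu](\omega_{\delta}*f)\|_p \lesssim \|f\|_p + \sum_{k \geq 1}2^{k(2/p-1)}(1 + 2^k\delta)^{-2}\|\Delta_kf\|_p.
\end{equation*}
For $p < 2$, this is $O(\delta^{1-2/p}\|f\|_p)$. For $p = 2$, it is $O((\log\delta^{-1})^{1/2}\|f\|_2)$ by Cauchy--Schwarz.
\end{proof}

\subsection{Sharpness}
We finish with the lower bounds, which are variants of standard examples.

\begin{proof}[Proof (of the lower bounds in Theorem~\ref{thm: disc})]
Let $K$ be any convex body. Testing on a large ball shows that the operator norm is $\gtrsim 1$. The set $2K \setminus K$ has positive measure, and if $-x$ belongs to it, then $0 \in x + r\partial K$ for some $r \in [1,2]$. For this radius, $|C^{\delta}(x,r) \cap B(0,t)| \gtrsim \delta t^d$ whenever $\delta \leq t \leq 1$.

Taking $f = 1_{B(0,\delta)}$ gives $M_K^{\delta}f(x) \gtrsim \delta^d$, and hence the lower bound $\delta^{d-n/p}$. Taking $f(y) = (|y| + \delta)^{-d}1_{B(0,1)}(y)$ gives $M_K^{\delta}f(x) \gtrsim \log\delta^{-1}$, whereas $\|f\|_{p_n} \sim (\log\delta^{-1})^{1/p_n}$. This yields the lower bound $(\log\delta^{-1})^{1/n}$.
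\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm: main} c))]
By the preceding proof and \eqref{eq: domination}, no $M_K$ is bounded on $L^p$ for $p \leq p_n$. So we may assume that $t := 2 + 1/s$ exceeds $n$. Let
\begin{equation*}
 K := \{y \in \R^n : |y'|^t + y_n^2 \leq 1\}.
\end{equation*}
The curvature is positive away from the two poles, and near them $\kappa \sim |y'|^{(t-2)d}$. Hence $(\mathrm{C}_s)$ holds. Let $f$ be the product of $(|y_n| + \delta)^{-d/t}$ with a continuous cutoff to $B(0,10)$. If $|x'| \leq 1$ and $-2 \leq x_n \leq -1$, then the choice $r = -x_n$ gives
\begin{equation*}
 M_Kf(x) \gtrsim \int_{|y'| < 1/2}(|y'|^t + \delta)^{-d/t}\,\ud y' \gtrsim \log\delta^{-1},
\end{equation*}
and the same bound holds for $M_K^{\delta}f(x)$. However, $\|f\|_p \lesssim (\log\delta^{-1})^{d/t}$ for all $p \leq t/d = p_{n,s}$. Since $d < t$, letting $\delta \to 0$ completes the proof.
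\end{proof}

\end{document}
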